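\documentclass[12pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks]{hyperref}

\newcommand{\N}{\mathbb N}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\Hinf}{\mathcal H^\infty}
\newcommand{\HL}{\mathcal HL_0}
\newcommand{\G}{\mathcal G^\infty}
\newcommand{\Go}{\mathcal G_0}
\newcommand{\A}{\mathcal A}
\newcommand{\m}{\mathbf m}
\newcommand{\ii}{\mathrm i}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

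\title[Isomorphic classification of spaces of holomorphic functions]{Isomorphic classification of spaces of bounded and of Lipschitz holomorphic functions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\keywords{Banach space; holomorphic function; Lipschitz function; linearization; complemented subspace}
\subjclass[2020]{Primary 46E15, 46E50; Secondary 46B03, 46B28}

\begin{abstract}
Let $X$ be any complex Banach space of dimension at least two, with open unit ball $B_X$. We prove that Mujica's predual $\G(B_X)$ of $\Hinf(B_X)$ contains a complemented copy of Johnson's space $C_1$, the $\ell_1$-sum of a dense sequence of finite dimensional spaces. It follows that $\Hinf(B_X)$ is isomorphic to $C_1^*$ whenever $X$ is separable, so its isomorphism class depends neither on $X$ nor on its norm. The same holds for the holomorphic Lipschitz space $\HL(B_X)$ and its predual under a mild condition, satisfied if $X$ is reflexive, has separable dual or has a monotone basis. As applications, for every separable $X$ the space $\Hinf(B_{X^{**}})$ is isomorphic to a complemented subspace of $\Hinf(B_X)^{**}$, which settles the separable case of a question of Cabello S\'anchez and Garc\'ia, and $\G(B_X)$ has a Schauder basis if $X$ is separable and has the metric approximation property.
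\end{abstract}

\maketitle

\section{Introduction}

A linearization theorem turns questions about a class of non-linear functions into questions about a single Banach space. For the space $\Hinf(B_X)$ of bounded holomorphic functions on the ball of a complex Banach space, this is the predual $\G(B_X)$ constructed by Mujica \cite{Mu}. For the space $\HL(B_X)$ of holomorphic Lipschitz functions vanishing at $0$, it is the predual $\Go(B_X)$ of Aron, Dimant, Garc\'ia-Lirola and Maestre \cite{ADGM}. Both preduals contain complemented copies of $X$ and of $\ell_1$, and both inherit the metric approximation property (MAP) from $X$. Our aim is to determine what $\Hinf(B_X)$ and $\HL(B_X)$ are as Banach spaces.

The classical results suggest that the answer should depend strongly on $X$. Ball and polydisc algebras are not isomorphic in several variables \cite{He}, neither is isomorphic to the disc algebra \cite{MP}, and the polydisc algebra determines the number of variables \cite{Bo2}. Known isomorphisms usually come from a close relation between the underlying spaces. For instance, $\HL(B_X)$ and $\HL(B_Y)$ are isometric if $X$ and $Y$ are symmetrically regular and have isometric duals \cite[Section 4.1]{ADGM}. Much more is known in one variable, where $\HL(\D)$ is isometric to $\Hinf(\D)$. This space is isomorphic to its $\ell_\infty$-sum \cite{Wo} and its predual has cotype $2$ \cite{Bo1}. According to the recent preprints \cite{AP1,AP2} it fails the approximation property, and therefore so does every $\Hinf(B_X)$.

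We show that, from dimension two on, there is no dependence on $X$ at all. For every separable $X$ with $\dim X\ge2$, the space $\Hinf(B_X)$ is isomorphic to the universal dual space $C_\infty$ of Johnson \cite{Jo}. No smoothness, symmetry or approximation property is assumed, and the norm is arbitrary. The last point matters, since $B_X$ changes with the norm and $X$ need not have any $1$-complemented subspace of dimension two. Under a mild additional hypothesis, $\HL(B_X)$ is isomorphic to the same space.

The main task is to place an arbitrary finite dimensional space, well complemented, in the predual. We build functionals which satisfy prescribed linear relations up to an error. The error is large, but it lives where the function that tests the functionals is small. This allows us to repeat the construction at many scales, in such a way that the useful parts add up while the errors are orthogonal. The way in which each new term is added is borrowed from the constructions of inner functions by Aleksandrov \cite{Al} and L\o w \cite{Lo}. We do this first on the bidisc. A dichotomy for the shape of the unit sphere then carries the result to every Banach space.

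\subsubsection*{Notation}
All spaces are complex, and $S_X$ is the unit sphere of $X$. For a function $f$ on $B_X$ we write $\|f\|$ for the supremum norm and $L(f)$ for the Lipschitz constant. If $f$ is holomorphic, then $L(f)=\|df\|$, and $P^nf$ denotes its $n$-homogeneous Taylor term at $0$. A polynomial is of finite type if it is a polynomial in finitely many elements of $X^*$.

Each $f\in\Hinf(B_X,Y)$ has a linearization $T_f\colon\G(B_X)\to Y$ of norm $\|f\|$, and each $f\in\HL(B_X,Y)$ has one on $\Go(B_X)$ of norm $L(f)$. On bounded subsets of $\Hinf(B_X)$ and $\HL(B_X)$, weak-star convergence is pointwise convergence \cite{Mu,ADGM}. The radial derivative $Rf(x)=df(x)(x)$ is a contraction from $\HL(B_X)$ to $\Hinf(B_X)$. It is the adjoint of an operator $R_*\colon\G(B_X)\to\Go(B_X)$, and $T_{Rf}=T_fR_*$.

We fix a sequence $(E_k)$ of finite dimensional spaces which is dense for the Banach--Mazur distance in each dimension, with every term repeated infinitely often. We put $C_1=(\sum E_k)_{\ell_1}$ and $C_\infty=C_1^*$. Normalized Haar measure on $\T$ or $\T^2$ is denoted by $\m$.

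\subsubsection*{Organization of the paper}
Section \ref{sec:main} states the main theorem and derives the classification from it. Section \ref{sec:bidisc} treats the bidisc. Section \ref{sec:flat} introduces round spaces and proves the theorem for spaces which are not round, while Section \ref{sec:round} deals with round ones. Section \ref{sec:appl} contains the applications to biduals and to bases.

\section{The isomorphism class of $\Hinf(B_X)$ and $\HL(B_X)$}\label{sec:main}

For Lipschitz functions we use the following condition.
\begin{enumerate}
\item[(S)] $X$ has a $1$-complemented subspace of dimension at least two whose norm is Fr\'echet differentiable (in the real sense) on a dense set.
\end{enumerate}
Among spaces of dimension at least two, (S) holds for all Asplund spaces \cite{DGZ}. In particular it holds for every equivalent norm on a reflexive space or on a space with separable dual. It also holds whenever there is a $1$-complemented two dimensional subspace, as in $L_1(\mu)$, $C(K)$ or any space with a monotone basis.

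\begin{theorem}\label{th:main}
Let $X$ be a complex Banach space with $\dim X\ge2$.
\begin{enumerate}[(a)]
\item $\G(B_X)$ has a complemented subspace isomorphic to $C_1$.
\item If $X$ satisfies {\rm(S)}, the same is true of $\Go(B_X)$.
\end{enumerate}
The constants involved do not depend on $X$.
\end{theorem}

The proof occupies Sections \ref{sec:bidisc}--\ref{sec:round}. To deduce the classification we recall an argument of Johnson \cite{Jo}.

\begin{lemma}\label{lem:johnson}
If a Banach space $Z$ has a dense subset of cardinality at most $\aleph$, an infinite cardinal, then $Z^*$ is isomorphic to a complemented subspace of $\ell_\infty(\aleph,C_\infty)$.
\end{lemma}

\begin{proof}
Let $V$ run through the spans of the finite subsets of the dense set. The isometry $z^*\mapsto(z^*|_V)_V$ of $Z^*$ into $(\sum_VV^*)_{\ell_\infty}$ has a contractive left inverse, given by pointwise limits along an ultrafilter that refines the order filter. Each $V$ is $2$-isomorphic to some $E_k$.
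\end{proof}

\begin{theorem}\label{th:class}
Let $X$ be a separable complex Banach space with $\dim X\ge2$. Then $\Hinf(B_X)$ is isomorphic to $C_\infty$. If $X$ satisfies {\rm(S)}, so is $\HL(B_X)$.
\end{theorem}

\begin{proof}
The preduals are separable, so by Lemma \ref{lem:johnson} both spaces are isomorphic to complemented subspaces of $\ell_\infty(\N,C_\infty)\equiv C_\infty$. By Theorem \ref{th:main} they contain complemented copies of $C_\infty$. Pe\l czy\'nski's decomposition method gives the result.
\end{proof}

\begin{remark}
The restriction $\dim X\ge2$ is necessary in both theorems, because $\Hinf(\D)^*$ has cotype $2$ \cite{Bo1} and $C_1$ has no finite cotype. Theorem \ref{th:main} also shows that this theorem of Bourgain fails on every ball of dimension greater than one.
\end{remark}

Theorem \ref{th:main} will be obtained through the following criterion.

\begin{lemma}\label{lem:sum}
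Let $F_k\in\Hinf(B_X,E_k)$ and let $S_k\colon E_k\to\G(B_X)$ be operators such that, for all $x\in B_X$ and $k,l\in\N$,
\[
\sum_k\|F_k(x)\|\le C,\qquad \|S_k\|\le C,\qquad \|T_{F_k}S_l-\delta_{kl}I\|\le4^{-\max\{k,l\}}.
\]
Then the identity of $C_1$ factors through $\G(B_X)$ with constant $2C^2$. If moreover $F_k=RJ_k$ with $J_k(0)=0$ and $\sum_k\|dJ_k(x)\|\le C$, the same holds for $\Go(B_X)$.
\end{lemma}

\begin{proof}
We have $F=(F_k)\in\Hinf(B_X,C_1)$, and the $S_k$ define an operator $S\colon C_1\to\G(B_X)$. Both have norm at most $C$. Since $\|T_FS-I\|\le1/2$, the operator $T_FS$ has an inverse of norm at most $2$. In the second case $J=(J_k)\in\HL(B_X,C_1)$ and $T_FS=T_J(R_*S)$.
\end{proof}

\section{Finite dimensional spaces in $\G(\D^2)$}\label{sec:bidisc}

\subsection{A reduction}
Let $E\neq\{0\}$ be a finite dimensional normed space. We fix a Euclidean norm $|\cdot|\ge\|\cdot\|$ on $E$. We also fix a symmetric set $\{e_1,\dots,e_M\}\subset S_E$ such that each vector of $\overline B_E$ is of the form $\sum a_je_j$ with $\sum|a_j|\le2$. The space of relations $\{c\in\C^M:\sum c_je_j=0\}$ contains $(1,\dots,1)$. Hence it has a basis $c^1,\dots,c^r$ with all coordinates $c^l_j\ne0$, which we fix as well.

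For a measure $\nu$ on a compact subset of $S_X$, let $[\nu]$ be the functional $f\mapsto\int f\,d\nu$ on polynomials, normed by duality with the supremum norm. For elements of $\G(B_X)$ this dual norm is the usual one, as Ces\`aro means show.

\begin{definition}\label{def:stage}
Let $C,\eta>0$ and $K\in\N$ be given, and let $0\le k\le K$. A \emph{stage of order $k$} consists of a finite type polynomial $F\colon X\to E$ with $F(0)=0$ and $\|F\|<1$, elements $s_1,\dots,s_M\in\G(B_X)$, a probability measure $\mu$ on a compact subset of $S_X$, and $\tau_1,\dots,\tau_r\in L_2(\mu)$, such that for all $j$ and $l$
\begin{gather}
\|s_j\|\le Ck,\qquad \Big\|T_Fs_j-\frac k4e_j\Big\|\le k\eta,\label{eq:st1}\\
\Big\|\sum_jc^l_js_j-[\tau_l\mu]\Big\|\le k\eta,\label{eq:st2}\\
\int|F|^2\,d\mu\le\frac k{4K},\qquad\int|\tau_l|^2\,d\mu\le kK\eta^2.\label{eq:st3}
\end{gather}
\end{definition}

Any $\mu$, with all the other data equal to zero, gives a stage of order $0$. By \eqref{eq:st3}, every stage satisfies
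\begin{equation}\label{eq:room}
\int(1-\|F(x)\|)\,d\mu(x)\ge\frac12.
\end{equation}

\begin{lemma}\label{lem:stage}
If $\eta$ is small enough, depending only on the data fixed for $E$, then for any stage of order $K$ there is an operator $S\colon E\to\operatorname{span}\{s_j\}$ with $T_FS=I$ and $\|S\|\le16C+2$.
\end{lemma}

\begin{proof}
Define $U\colon\ell_1^M\to\G(B_X)$ by $Ua=\frac4K\sum a_js_j$. Then $\|U\|\le4C$, and $\|Uc^l\|\le8\eta$ by \eqref{eq:st2} and \eqref{eq:st3}. Let $\iota$ be a linear right inverse of $a\mapsto\sum a_je_j$. For $e\in\overline B_E$, the vector $\iota e$ is the sum of a vector of norm at most $2$ and a relation of norm at most $\|\iota\|+2$. So for small $\eta$ we have $\|U\iota\|\le8C+1$ and $\|T_FU\iota-I\|\le4\eta\|\iota\|\le1/2$. Take $S=U\iota(T_FU\iota)^{-1}$.
\end{proof}

\subsection{The construction on the bidisc}
Let now $X=\ell_\infty^2$, with coordinates $(z,w)$. For $g\in L_1(\T^2)$ we write $[g]=[g\m]$. Thus $[g]=0$ exactly when every monomial in the Fourier series of $g$ has a positive exponent of $z$ or of $w$. The map $g\mapsto[g]$ is a quotient operator onto $\G(\D^2)$.

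We first encode the relations of $E$ in a grid of analytic discs. At this point there is no control of the supremum norm.

\begin{lemma}\label{lem:grid}
For each $\eta>0$ there are an $E$-valued function $h$ in the bidisc algebra, divisible by $zw$, and measures $\sigma_j,\nu_l$ on $\T^2$ such that $\sum_jc_j^l[\sigma_j]=[\nu_l]$ and
\[
\Big\|\int h\,d\sigma_j-e_j\Big\|<\eta,\qquad\int\|h(x)\|\,d|\sigma_j|(x)\le1,\qquad\int\|h(x)\|\,d|\nu_l|(x)<\eta.
\]
\end{lemma}

\begin{proof}
We work on $\mathbb H^2$, where $\mathbb H$ is the upper half-plane, and write $A(\mathbb H)$ for the disc algebra of $\mathbb H$. Put $s=w-z$ and $t=w+1/z$. For small $\eps>0$ let $a_j=j\eps$ and $b_l=l\eps$. The sets
\[
V_j=\{s=a_j\},\qquad W_l=\{t=b_l\}
\]
are the graphs of the automorphisms $z+a_j$ and $b_l-1/z$ of $\mathbb H$. The function $z+1/z$ maps $\mathbb H$ conformally onto the complement of $\{x\in\R:|x|\ge2\}$. So $V_j$ and $W_l$ meet in exactly one point $x_{lj}$. Its first coordinate $z_{lj}$ solves $z+1/z=b_l-a_j$ and tends to $\ii$ as $\eps\to0$.

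By exponentiating an interpolating function, choose an invertible $q_j\in A(\mathbb H)$ with $q_j(z_{lj})=c^l_j$ for all $l$. Let $L_j$ be the polynomial of degree less than $r$ with $L_j(b_l)=c^l_j$. Put $\ell(s)=\prod_j(s-a_j)$ and $\vartheta(t)=\prod_l(t-b_l)$. The function
\[
g_j(z)=\frac{q_j(z)-L_j(a_j+z+1/z)}{\vartheta(a_j+z+1/z)}
\]
has removable singularities at the $z_{lj}$ and belongs to $A(\mathbb H)$. Define
\[
h_0=\sum_j\frac{\ell(s)}{s-a_j}\big(L_j(t)+g_j(z)\vartheta(t)\big)e_j.
\]
Then
\[
h_0=\ell'(a_j)q_j(z)e_j\ \text{ on }V_j,\qquad h_0=\ell(s)\sum_j\frac{c^l_je_j}{s-a_j}\ \text{ on }W_l.
\]

For $\xi\in\mathbb H$ let $\omega_{j,\xi}$ be the harmonic measure of $\xi$, carried to the boundary of $V_j$. Let $\nu_l'$ be the finite measure $ds/(2\pi\ii\,\ell(s))$ on the boundary of $W_l$. By the residue theorem, $\int f\,d\nu_l'=\sum_jf(x_{lj})/\ell'(a_j)$ for $f$ in the bidisc algebra. Hence the measures
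\[
\sigma_j=\frac{\omega_{j,\ii}}{\ell'(a_j)q_j},\qquad\nu_l=\nu_l'+\sum_jc_j^l\,\frac{\omega_{j,\ii}-\omega_{j,z_{lj}}}{\ell'(a_j)q_j}
\]
satisfy $\sum_jc^l_j[\sigma_j]=[\nu_l]$. Clearly $\int h_0\,d\sigma_j=e_j$ and $\int\|h_0(x)\|\,d|\sigma_j|=1$. On the boundary of $W_l$ the variable $s$ is real, $|s|\ge1$, and each value is taken at most twice. Since $\sum_jc_j^le_j=0$, we have $h_0/\ell(s)=O(\eps|s|^{-2})$ there. Also $\|\omega_{j,\ii}-\omega_{j,z_{lj}}\|\to0$. Thus $\int\|h_0(x)\|\,d|\nu_l|<\eta$ for small $\eps$.

It remains to remove the poles of $h_0$ on the boundary. For $\delta>0$ identify $\mathbb H^2$ with $\D^2$ through $Z=\frac{1+\ii\delta z}{1-\ii\delta z}$ and $W=\frac{1+\ii\delta w}{1-\ii\delta w}$, and put
\[
h=ZW\Big(\frac z{(z+\ii\delta)(1-\ii\delta z)(1-\ii\delta w)}\Big)^nh_0.
\]
For a fixed large $n$ this function is in the bidisc algebra. The factor in front of $h_0$ is bounded by $1$ and tends to $1$ almost everywhere for our measures as $\delta\to0$. So any small $\delta$ will do.
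\end{proof}

Next we make the function bounded. The price is a new error term $\kappa_l\beta$, concentrated where the function is small. The scalar factor used below is of the kind that defines distinguished varieties \cite{AM}, and $\beta$ approximates a Clark measure on its zero set.

\begin{lemma}\label{lem:block}
For each $\eta>0$ there are $K\in\N$, a polynomial $\Phi\colon\C^2\to E$ divisible by $zw$ with $\|\Phi\|\le1$, and continuous functions $\sigma_j,\nu_l,\kappa_l$ and $\beta\ge0$ on $\T^2$ such that
\begin{enumerate}[(a)]
\item $\sigma_j$ and $\nu_l$ have mean zero, $\|\sigma_j\|_1<4$, $\|\nu_l\|_1<\eta$ and $\|\int\Phi\sigma_j\,d\m-e_j\|<\eta$;
\item $[\beta]=[1]$ and $\sum_jc^l_j[\sigma_j]=[\nu_l+\kappa_l\beta]$;
\item $\int|\Phi|^2\beta\,d\m<1/(4K)$ and $\int|\kappa_l|^2\beta\,d\m<K\eta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:grid} with $\eta/4$, and call the measures $\sigma_j^0,\nu_l^0$. For small $\delta>0$ the weight $\omega(x)=\|h(x)\|+\delta$ satisfies $\int\omega\,d|\sigma_j^0|<3/2$ and $\int\omega\,d|\nu^0_l|<\eta/4$. Every real trigonometric polynomial has the form $\Re(u_1(z,w)+u_2(z,\bar w))$ with polynomials $u_1,u_2$. We approximate $-\log\omega$ in this way, and then approximate $e^{u_1}$ and $e^{u_2}$ by Taylor polynomials. This gives polynomials $g=g(z,w)$ and $q=q(z,\bar w)$, without zeros on the closed bidisc of their respective variables, with $3/4<\omega|gq|<1$ on $\T^2$.

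Multiply $h$ by $g$, divide the measures by $g$, and replace all of them by Fej\'er means of high order. Keeping the names, $h$ is now a polynomial divisible by $zw$, and $\sigma_j^0,\nu_l^0$ are trigonometric polynomials. They satisfy $\sum_jc^l_j[\sigma^0_j]=[\nu^0_l]$ and
\[
\sup_{\T^2}\|qh\|<1,\quad\|\sigma_j^0/q\|_1<2,\quad\|\nu_l^0/q\|_1<\frac\eta2,\quad\Big\|\int h\sigma^0_j\,d\m-e_j\Big\|<\eta.
\]
Let $d$ bound the moduli of all the exponents in $q,\sigma_j^0,\nu_l^0$, let $n=2d+1$, and put on $\T^2$
\[
\theta=z^n\bar w^n\,\bar q/q,\qquad\chi=2\bar w^n/q,\qquad\Phi=\tfrac12(w^nq-z^n\bar q)h.
\]
Then $\Phi$ is a polynomial in $(z,w)$ divisible by $zw$, $\|\Phi\|\le1$ and $\Phi\chi=(1-\theta)h$. The exponents $(a,b)$ of $(z,w)$ in the Fourier series satisfy
\begin{equation}\label{eq:spectra}
\begin{aligned}
a>d,\ b<-d&\quad\text{for }\theta,\\
a\ge0,\ b\le-n&\quad\text{for }\chi,\\
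b\ge0&\quad\text{for }\chi\bar\theta=2\bar z^n/\bar q.
\end{aligned}
\end{equation}
In particular $\int\theta h\sigma_j^0\,d\m=0$, and $\sigma_j=\chi\sigma_j^0$, $\nu_l=\chi\nu_l^0$ satisfy (a).

Write $\sum_jc^l_j\sigma_j^0-\nu_l^0=\alpha_l+\gamma_l$, where $\alpha_l$ collects the monomials with $a>0$. All the monomials of $\gamma_l$ then have $b>0$. Put $\kappa_l=\chi\gamma_l$. By \eqref{eq:spectra}, for $i\ge1$ the functions $\chi\alpha_l$, $\theta^i$ and $\kappa_l\theta^i$ contain only positive powers of $z$, while $\bar\theta^i$ and $\kappa_l\bar\theta^i$ contain only positive powers of $w$. Therefore (b) holds for the Poisson kernel $\beta=\sum_{i\in\mathbb Z}\varrho^{|i|}\theta^i$, for any $\varrho\in(0,1)$. Choose $K$ with $\max_l\|\kappa_l\|_\infty^2<K\eta^2$. Since $\int|1-\theta|^2\beta\,d\m=2(1-\varrho)$, we obtain (c) by taking $\varrho$ close to $1$.
\end{proof}

\begin{proposition}\label{prop:bidisc}
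For every finite dimensional $E$ there are a polynomial $H\colon\C^2\to E$, divisible by $zw$, and an operator $S\colon E\to\G(\D^2)$ such that $\|H\|\le1$, $\|S\|\le66$ and $T_HS=I$.
\end{proposition}

\begin{proof}
Fix $\eta$ as in Lemma \ref{lem:stage}, take the objects of Lemma \ref{lem:block}, and let $C=4$. It suffices to reach a stage of order $K$. In our stages $F$ will be divisible by $zw$ and $\mu=\rho\m$, with $\rho$ and $\tau_l$ continuous. We start with $\rho=1$.

Given a stage of order $k<K$, use \eqref{eq:room} to choose a trigonometric polynomial $u$ with $0\le u(x)<1-\|F(x)\|$ on $\T^2$ and $\int u\rho\,d\m=1/4$. Write $g^{(N)}(z,w)=g(z^N,w^N)$ and set
\[
F'=F+u\Phi^{(N)},\quad s_j'=s_j+[\rho\sigma_j^{(N)}],\quad\rho'=\rho\beta^{(N)},\quad\tau_l'=\tau_l+\kappa_l^{(N)}.
\]
For large $N$, $F'$ is a polynomial divisible by $zw$ and $\|F'\|<1$.

We let $N\to\infty$ and use that $\int vg^{(N)}\,d\m\to\int v\,d\m\int g\,d\m$ for integrable $v$ and continuous $g$. The functions $\Phi$, $\sigma_j$, $\Phi\beta$ and $\kappa_l\beta$ have mean zero by Lemma \ref{lem:block}(a),(b). Hence $\|\rho\sigma_j^{(N)}\|_1\to\|\sigma_j\|_1$, $\int\rho'\,d\m\to1$ and
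\begin{align*}
T_{F'}s_j'&\to T_Fs_j+\frac14\int\Phi\sigma_j\,d\m,\\
\int|F'|^2\rho'\,d\m&\to\int|F|^2\rho\,d\m+\int u^2\rho\,d\m\int|\Phi|^2\beta\,d\m,\\
\int|\tau_l'|^2\rho'\,d\m&\to\int|\tau_l|^2\rho\,d\m+\int|\kappa_l|^2\beta\,d\m.
\end{align*}
If $g$ is continuous and $[g]=0$, then $\|[vg^{(N)}]\|\to0$ for every continuous $v$, because this functional is eventually zero when $v$ is a trigonometric polynomial. Applying this to $\beta-1$ and to $\sum_jc_j^l\sigma_j-\nu_l-\kappa_l\beta$, we get
\[
\sum_jc^l_js_j'-[\tau_l'\rho']=\sum_jc^l_js_j-[\tau_l\rho]+[\rho\nu_l^{(N)}]+o(1).
\]
So \eqref{eq:st1}--\eqref{eq:st3} hold for $k+1$, with strict inequalities in the limit. After normalizing $\rho'$, a large $N$ gives a stage of order $k+1$.
\end{proof}

\section{Relation between $\G(\D^2)$ and $\G(B_X)$ when $X$ is not round}\label{sec:flat}

For $y\in S_X$, $t>0$ and $\psi\in X^*$ with $\psi(y)=0$, put
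\begin{gather*}
D(y,t)=\{h\in X:\|y+\lambda h\|\le1+t\text{ for all }|\lambda|\le1\},\\
|\psi|_{y,t}=\sup\{|\psi(h)|:h\in D(y,t)\}.
\end{gather*}

\begin{definition}
We say that $X$ is \emph{round} if there is an integer $A\ge2$ such that $|\psi|_{y,t/A}\le\frac12|\psi|_{y,t}$ for all $y\in S_X$, $0<t\le1$ and $\psi\in X^*$ with $\psi(y)=0$.
\end{definition}

If $X$ is not round, there are analytic discs lying very close to the sphere in comparison with their size. We say that $(\varphi_n,\gamma_n,w_n,N_n)$ is a \emph{flat sequence} if $\varphi_n\in S_{X^*}$, $\gamma_n\colon\D\to B_X$ is holomorphic, $w_n$ is a holomorphic map into $\D$ defined on a ball $r_nB_X$ with $r_n>1$, $N_n\to\infty$ are integers, and for each $\lambda\in\D$
\[
L(w_n|_{B_X})/N_n\to0,\qquad N_n\big(\varphi_n(\gamma_n(\lambda))-1\big)\to0,\qquad w_n(\gamma_n(\lambda))\to\lambda.
\]
We use Lempert's theorem in the form given by Dineen, Timoney and Vigu\'e \cite{DTV}: on a convex domain of a Banach space, the infinitesimal Carath\'eodory and Kobayashi metrics coincide.

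\begin{lemma}\label{lem:flat}
If $X$ is not round, it admits a flat sequence.
\end{lemma}

\begin{proof}
Let $n\ge2$. There are $y$, $t_0\le1$ and $\psi$ with $|\psi|_{y,t_0n^{-2n}}>\frac12|\psi|_{y,t_0}$. Let $\chi(t)$ be the supremum of $|\psi(\gamma'(0))|$ over all holomorphic $\gamma\colon\D\to(1+t)B_X$ with $\gamma(0)=y$. Then $|\psi|_{y,t}\le\chi(t)\le2|\psi|_{y,t}$. The first inequality comes from affine discs, and the second from
\[
y+\frac{\varrho\lambda}2\gamma'(0)=\int_\T\gamma(\varrho\zeta)\big(1+\Re(\lambda\bar\zeta)\big)\,d\m(\zeta)\qquad(0<\varrho<1,\ |\lambda|\le1).
\]
Thus $\chi(t_0n^{-2n})>\chi(t_0)/4$, and so $\chi(t/n^2)>4^{-1/n}\chi(t)$ for some $t\le1$.

Take $\gamma\colon\D\to(1+t/n^2)B_X$ with $\gamma(0)=y$ and $|\psi(\gamma'(0))|>4^{-1/n}\chi(t)$. The Kobayashi length of $\gamma'(0)$ at $y$ in $(1+t)B_X$ exceeds $4^{-1/n}$. Hence there is a holomorphic $w_n\colon(1+t)B_X\to\D$ with $w_n(y)=0$ and $(w_n\circ\gamma)'(0)>4^{-1/n}$. By the Schwarz lemma, $w_n\circ\gamma$ tends to the identity as $n\to\infty$. By Cauchy's inequality, $\|dw_n\|\le2/t$ on $(1+t/2)B_X$.

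Choose $\varphi_n\in S_{X^*}$ with $\varphi_n(y)=1$. Since $\Re(\varphi_n\circ\gamma-1)\le t/n^2$, Carath\'eodory's inequality gives $|\varphi_n(\gamma(\lambda))-1|\le2t/(n^2(1-|\lambda|))$. It remains to put $\gamma_n=\gamma/(1+t/n^2)$ and $N_n=\lceil n/t\rceil$.
\end{proof}

\begin{proposition}\label{prop:flat}
If $X$ is not round, then all the hypotheses of Lemma \ref{lem:sum}, including those on $J_k$, can be met with $C=132$.
\end{proposition}

\begin{proof}
We first attach to a flat sequence operators $\Lambda_n\colon\Hinf(B_X)\to\Hinf(\D^2)$. Write $N=N_n$, let $\mathcal P_z$ be the Poisson kernel, let $\mathcal K_N$ be the Fej\'er kernel of degree $N-1$, and put
\[
\Lambda_nf(z,\lambda)=\int_\T f(\zeta\gamma_n(\lambda))\big(\mathcal P_z(\zeta^N)-1\big)\mathcal K_N(\zeta)\,d\m(\zeta).
\]
The terms $\bar z^i\zeta^{iN}$, $i\ge1$, of the Poisson kernel contribute nothing, so $\Lambda_nf$ is holomorphic. Since $\int g(\zeta^N)\mathcal K_N\,d\m=\int g\,d\m$, we have $\|\Lambda_n\|\le2$. Also $\Lambda_n$ is the adjoint of an operator $\Lambda_{n*}\colon\G(\D^2)\to\G(B_X)$. The mass of $\mathcal K_N$ on $\{|\zeta-1|>s/N\}$ is $O(1/s)$. So for any bounded sequence $(f_n)$ with $L(f_n)=o(N_n)$ and any $i\ge1$ we have, pointwise,
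\begin{equation}\label{eq:Lambda}
\Lambda_nf_n\to0,\qquad\Lambda_n(\varphi_n^{iN}f_n)(z,\lambda)-z^if_n(\gamma_n(\lambda))\to0.
\end{equation}

We construct inductively $J_k$, $F_k=RJ_k$, $S_k$ and scalar polynomials $b_k$ with $b_k(0)=1$, starting from $b_1=1$. Each $J_k$ will be bounded and holomorphic on a ball of radius greater than $1$, so that $F_k$ is Lipschitz on $B_X$.

At step $k$ take $H=\sum_{i\ge1}z^iH_i(\lambda)$ and $S$ from Proposition \ref{prop:bidisc} for $E_k$. A flat sequence remains flat if we replace it by $(\bar\omega_n\varphi_n,\omega_n\gamma_n,w_n(\bar\omega_n\,\cdot),N_n)$ with $\omega_n\in\T$. By the maximum principle we may thus assume $|b_k(\gamma_n(0))|\ge1$. Passing to a subsequence, $b_k\circ\gamma_n\to\beta\in\Hinf(\D)$ pointwise, with $\|\beta\|\ge1$.

We may also replace $\gamma_n,w_n$ by $\gamma_n\circ\phi,\phi^{-1}\circ w_n$ for a fixed automorphism $\phi$ of $\D$. This changes $\beta$ into $\beta\circ\phi$. If $\phi$ runs through a sequence with $|\beta(\phi(0))|\to\|\beta\|$, then a subsequence of $\beta\circ\phi$ converges pointwise to a constant $c$ with $|c|\ge1$. So we may assume that
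\begin{equation}\label{eq:beta}
\|c^{-1}T_{\beta H}S-I\|<4^{-k},\qquad\text{where }(\beta H)(z,\lambda)=\beta(\lambda)H(z,\lambda).
\end{equation}

Choose a polynomial $a$ with $a(0)=0$, $a(1)=1$ and $|a|+|1-a|<1+2^{-k}$ on $\overline\D$. It is obtained by approximating a dilation of a Riemann map onto the ellipse given by this inequality. Put
\[
J_k=b_k\,a(\varphi_n)\sum_{i\ge1}\frac{\varphi_n^{iN}}{iN}H_i(w_n),\quad S_k=c^{-1}\Lambda_{n*}S,\quad b_{k+1}=b_k\big(1-a(\varphi_n)\big),
\]
with $n$ to be chosen. As $n\to\infty$ we have, uniformly on $B_X$,
\[
dJ_k=\Big(b_k\,a(\varphi_n)\sum_{i\ge1}\varphi_n^{iN-1}H_i(w_n)\Big)\otimes\varphi_n+o(1),
\]
and therefore $F_k=b_k\,a(\varphi_n)H(\varphi_n^N,w_n)+o(1)$. It follows that $F_k\to0$ pointwise. By \eqref{eq:Lambda}, also $\Lambda_nF_k\to\beta H$ and $\Lambda_nF_l\to0$ for $l<k$. All these sequences are bounded and the spaces $E_l$ are finite dimensional. Together with \eqref{eq:beta}, this gives the required bounds on $T_{F_k}S_l$, $T_{F_l}S_k$ and $T_{F_k}S_k-I$ for large $n$.

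Since $\|H/z\|\le1$, we can also ensure $\|dJ_k(x)\|\le|b_k(x)-b_{k+1}(x)|+2^{-k}$. Finally $|b_k-b_{k+1}|+|b_{k+1}|\le(1+2^{-k})|b_k|$, whence
\[
\sum_k\|F_k(x)\|\le\sum_k\|dJ_k(x)\|\le\prod_k(1+2^{-k})+1\le4.\qedhere
\]
\end{proof}

\section{The case of round spaces}\label{sec:round}

In this section $X$ is round and $\dim X\ge2$. We will repeat the iteration of Section \ref{sec:bidisc} on $B_X$ itself, with peak polynomials as the main tool.

\subsection{Peak polynomials}
The set $D(y,t)$ is absolutely convex and contains $t\overline B_X$. Convexity of the norm gives $\eps D(y,t)\subset D(y,\eps t)$ for $0<\eps\le1$. If $\varphi\in S_{X^*}$ and $\varphi(y)=1$, then $|\varphi|\le t$ on $D(y,t)$. Writing $y+\lambda h/2=\frac12(x+\lambda h)+\frac12(2y-x)$, we see that
\begin{equation}\label{eq:compare}
x\in S_X,\quad x-y\in D(y,t)\quad\Longrightarrow\quad D(x,t)\subset2D(y,t).
\end{equation}
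Roundness gives $|\psi|_{y,A^{-i}}\le2^{1-i}\|\psi\|$. Together with the bound on $\varphi$, this shows that the diameter of $D(y,t)$ tends to $0$ with $t$.

Let $\A(y,t)$ be the absolutely convex hull of the finite products of functionals $\phi\in\overline B_{X^*}$ with $|\phi(y)-1|\le t$. It is closed under products, and its elements have norm at most $1$. The next lemma is a quantitative relative of Arenson's theorem \cite{Ar}, which identifies complex extreme points with points of the Choquet boundary.

\begin{lemma}\label{lem:peak}
Let $y\in S_X$, let $\psi_1,\dots,\psi_d\in X^*$ vanish at $y$, let $m\ge2$ and $t=1/(dm)$. There is a homogeneous polynomial $P$ of degree $2d(m-1)$ such that $P(y)\ge e^{-2}$ and, for every $I\subset\{1,\dots,d\}$, possibly empty,
\[
P\prod_{i\in I}\psi_i\in\Big(\prod_{i\in I}8d\,|\psi_i|_{y,t}\Big)\A(y,t).
\]
\end{lemma}

\begin{proof}
Let $\Sigma=\{\phi\in\overline B_{X^*}:\phi(y)=1-t\}$ and $\Delta=\Sigma-\Sigma$. We claim that each $\psi$ vanishing at $y$ belongs to $\frac2t|\psi|_{y,t}(\Delta+\ii\Delta)$. The set $\Delta+\ii\Delta$ is convex and weak-star compact, and its support function at $h$ is at least $\sup_{\delta\in\Delta}|\delta(h)|$. So it suffices to show that $|\psi(h)|\le2|\psi|_{y,t}$ when this supremum is at most $t$.

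Fix $\varphi\in S_{X^*}$ with $\varphi(y)=1$. Subtracting a multiple of $y$, we may assume $\varphi(h)=0$. Since $(1-t)\varphi\in\Sigma$, we have $|\phi(h)|\le t$ for $\phi\in\Sigma$. Now let $\phi\in\overline B_{X^*}$ with $\phi(y)=1-s\ge0$. If $s\ge t$, then $\frac ts\phi+(1-\frac ts)\varphi\in\Sigma$, so $|\phi(h)|\le s$. If $s<t$, then $\frac{1-t}{1-s}\phi\in\Sigma$, so $|\phi(h)|\le2t$. In both cases $|\phi(y+\lambda h/2)|\le1+t$ for $|\lambda|\le1$. Thus $h/2\in D(y,t)$, and the claim follows.

For each $i$ write $\psi_i=\frac2t|\psi_i|_{y,t}\big(\phi_1-\phi_2+\ii(\phi_3-\phi_4)\big)$ with $\phi_1,\dots,\phi_4\in\Sigma$, and put
\[
P_i=\Big(\frac1m\sum_{k=0}^{m-1}\phi_1^k\phi_2^{m-1-k}\Big)\Big(\frac1m\sum_{k=0}^{m-1}\phi_3^k\phi_4^{m-1-k}\Big)\in\A(y,t).
\]
The first factor times $\phi_1-\phi_2$ equals $(\phi_1^m-\phi_2^m)/m$, and similarly for the second. So $P_i\psi_i\in8d|\psi_i|_{y,t}\A(y,t)$. Take $P=\prod_iP_i$; then $P(y)=(1-t)^{2d(m-1)}\ge e^{-2}$.
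\end{proof}

\subsection{A local copy of the bidisc construction}
For $x\in S_X$ and a trigonometric polynomial $\kappa$, let $[\kappa]_x\in\G(B_X)$ be the functional given on polynomials by $f\mapsto\int_\T f(\zeta x)\kappa(\zeta)\,d\m(\zeta)$. It is a finite combination of the functionals $f\mapsto P^nf(x)$, so it is norm continuous in $x$.

The next lemma replaces Lemma \ref{lem:block}. It is essential that $K$ does not depend on the point $y$ or on the scale.

\begin{lemma}\label{lem:local}
Given $E$ and $\eta>0$, there are $K\in\N$ and $B>0$ with the following property. Let $y\in S_X$ and $\varphi\in S_{X^*}$ satisfy $\varphi(y)=1$, let $\Psi\subset X^*$ be a non-empty finite set vanishing at $y$, and let $\delta>0$. Then there are a polynomial $\Phi\colon X\to E$, elements $\sigma_j\in\G(B_X)$, a finite family of points $x\in S_X$ with $\|x-y\|<\delta$, weights $\pi_x>0$ with sum $1$, and trigonometric polynomials $\kappa_{l,x}$ with frequencies below $-1/\delta$, such that
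\begin{enumerate}[(a)]
\item $\|\Phi\|\le1$, $\|\psi\Phi\|\le\delta$ for $\psi\in\Psi$, and $\Phi$ is a finite sum $\varphi^{n_0}\sum_i\Pi_iv_i$ with $n_0>1/\delta$, $\Pi_i\in\A(y,\delta)$, $v_i\in E$ and $\sum\|v_i\|\le B$;
\item $\|\sigma_j\|\le68e^5$, $\|T_\Phi\sigma_j-e_j\|<\eta$, $T_{\varphi^i\Phi}\sigma_j=0$ for $0<|i|\le1/\delta$, and $\sigma_j(f)$ depends on finitely many Taylor terms of $f$, all of degree greater than $1/\delta$;
\item $\big\|\sum_jc^l_j\sigma_j-\sum_x\pi_x[\kappa_{l,x}]_x\big\|\le\eta/2$;
\item $\sum_x\pi_x\sup_{\zeta\in\T}|\Phi(\zeta x)|^2\le\frac1{16K}$ and $\sum_x\pi_x\|\kappa_{l,x}\|_\infty^2\le\frac{64}{81}K\eta^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
We call a constant \emph{uniform} if it depends only on $A$, $\eta$ and the data fixed for $E$. Put $\eta_1=\eta/9$.

\emph{Step 1: choices on the bidisc.} Take $H$ and $S$ from Proposition \ref{prop:bidisc}. Lifting $Se_j$ to $L_1(\T^2)$ and taking Fej\'er means, we find trigonometric polynomials $g_j$ with
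\[
\|g_j\|_1<67,\qquad\Big\|\int Hg_j\,d\m-e_j\Big\|<\eta,\qquad\sum_jc^l_j[g_j]=0.
\]
Let $d$ bound the moduli of all the exponents in $H$ and $g_j$. Write $g_j(z,w)=\sum_{|k|\le d}g_{j,k}(w)\bar z^k$ and $\alpha_{l,k}=\sum_jc_j^lg_{j,k}$. For $k\ge0$ the function $\alpha_{l,k}$ contains only positive powers of $w$. Fix $0<\eps\le1/2$ with $(e^{d\eps}-1)\sum_k\|g_{j,k}\|_\infty<1$ for all $j$.

Given $\rho\ge2$ and $q\in\N$, let $\mathcal N$ be the set of $q$-th roots of unity and $G(s)=\exp\big(\frac\eps2s+\frac\eps{8\rho}s^2\big)$. Define
\[
r_{l,k}(s)=\frac1q\sum_{a\in\mathcal N}\frac{\alpha_{l,k}(a)}{s-a}\quad(k\ge0),\qquad r_{l,k}(s)=\frac1q\sum_{a\in\mathcal N}\frac{\alpha_{l,k}(a)G(s)}{(s-a)G(a)}\quad(k<0),
\]
and
\[
W(s)=\sup_{|z|\le1}|H(z,s)|\sum_l\Big(e^{3d\rho}\sum_{k\ge0}|r_{l,k}(s)|+3e^{-\eps(\Re s)_+}\sum_{k<0}|r_{l,k}(s)|\Big).
\]
We choose $\rho$ and then $q$ so that $\int_{|s|=\rho'}W\,|ds|<\eta_1/2$ for all $\rho'\in[\rho,2\rho]$. To see that this is possible, note that for $s=s_1+\ii s_2$ with $\rho\le|s|\le2\rho$,
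\[
\log|G(s)|-\eps(s_1)_+=-\frac\eps2|s_1|+\frac\eps{8\rho}(s_1^2-s_2^2)\le-\frac\eps{8\rho}|s|^2\le-\frac{\eps\rho}8.
\]
So the terms with $k<0$ contribute $O(\rho^de^{-\eps\rho/8})$, independently of $q$. For $k\ge0$ the Riemann sums $r_{l,k}(s)$ tend to $\int\alpha_{l,k}(w)(s-w)^{-1}\,d\m(w)=0$ as $q\to\infty$, uniformly for $|s|\ge2$. We also require $q>2d$ and $\frac1q\sum_{a\in\mathcal N}\int|g_j(z,a)|\,d\m(z)<67$.

\emph{Step 2: a complex line through $y$.} By Lemma \ref{lem:peak} and roundness there is a homogeneous $Q\in\A(y,\delta)$ with $Q(y)\ge e^{-2}$ and $\|\psi Q\|\le\delta$ for $\psi\in\Psi$. From now on $n$ is a large integer; in particular $n>\deg Q+d+1/\delta$.

Scale a non-zero $h\in\ker\varphi$ so that $\max_{|s|\le1}\|y+sh\|=\|y+h\|=1+\eps/n$. Note that $\|h\|\to0$ as $n\to\infty$. Put $x(s)=y+sh$ and $\hat x(s)=x(s)/\|x(s)\|$. Then
\[
1\le\|x(s)\|\le1+\frac\eps n\max\{1,|s|\}.
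\]
If $\phi\in S_{X^*}$ and $\phi(y+h)=1+\eps/n$, then $|\phi(y)|+|\phi(h)|\le1+\eps/n$, so $\phi(h)$ is real and at least $\eps/n$. Hence $\|x(s)\|\ge1+\frac\eps n\Re s$ when $\Re s\ge1$. For large $n$ we get
\begin{equation}\label{eq:growth}
\tfrac13e^{\eps(\Re s)_+}\le\|x(s)\|^n\le e^{3\rho}\qquad(|s|\le3\rho).
\end{equation}

If $\lambda y+\lambda'h\in D(y,1/n)$, then $|\lambda|\le1/n$. Thus $\lambda'h\in2D(y,1/n)\subset\frac2\eps D(y,\eps/n)$, and so $|\lambda'|\le2/\eps$. By the Hahn--Banach theorem there is $\psi_0\in X^*$ with $\psi_0(y)=0$, $\psi_0(h)=1$ and $|\psi_0|_{y,1/n}\le2/\eps$.

\emph{Step 3: the polynomial.} For $a\in\mathcal N$, the functional $\psi_a=\psi_0-a\varphi$ vanishes at $\hat x(a)$. Since $2\eps\le1$ we have $\hat x(a)-y\in D(y,1/n)$, so \eqref{eq:compare} gives $|\psi_a|_{\hat x(a),1/n}\le4/\eps+2$. Let $\eps'\in(0,1)$ be a small uniform constant. By roundness there is a uniform integer $A'\ge2$ such that $8d|\psi_a|_{\hat x(a),1/(dm)}\le\eps'$ for $m=A'n$.

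Apply Lemma \ref{lem:peak} at $\hat x(a)$, with $\psi_a$ repeated $d$ times. For large $n$ we obtain homogeneous polynomials $P_a\in\A(y,\delta)$ of degree $2d(m-1)$ with $P_a(\hat x(a))\ge e^{-2}$ and $P_a\psi_a^i\in\eps'\A(y,\delta)$ for $1\le i\le d$. Put
\[
p=\frac12Q\sum_{a\in\mathcal N}P_a,\qquad\Phi=p\,H(\varphi^n,\psi_0/\varphi).
\]
The degree $N$ of $p$ satisfies $(d+1)n\le N\le(2dA'+1)n$.

Expand $H(z,w)=\sum_{k=1}^d\sum_{i=0}^dv_{a,k,i}z^k(w-a)^i$. Then
\[
P_aH(\varphi^n,\psi_0/\varphi)=\sum_{k,i}\varphi^{kn-i}P_a\psi_a^i\,v_{a,k,i}.
\]
This gives the representation in (a), with $n_0=n-d$ and a uniform $B$. Since $\|H(z,a)\|\le|z|$, it also shows that this function is bounded on $B_X$ by $|\varphi P_a|+O(\eps')$. For $a\ne a'$ we have $|a-a'||\varphi P_aP_{a'}|=|P_aP_{a'}(\psi_a-\psi_{a'})|\le2\eps'$. Hence $\sum_a|\varphi P_a|\le1+O(\sqrt{\eps'})$ and $P_{a'}(\hat x(a))=O(\eps')$, with uniform implied constants. So for a suitable $\eps'$ and large $n$ we have $\|\Phi(x)\|\le|Q(x)|$ on $B_X$, which completes (a), and
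\begin{equation}\label{eq:nodes}
|p(x(a))|\ge|p(\hat x(a))|\ge e^{-5}\qquad(a\in\mathcal N).
\end{equation}

\emph{Step 4: the functionals.} Define
\[
\sigma_j(f)=\frac1q\sum_{a\in\mathcal N}\sum_{|k|\le d}g_{j,k}(a)\frac{P^{N+kn}f(x(a))}{p(x(a))}.
\]
Since $q>2d$, we have $T_\Phi\sigma_j=\int Hg_j\,d\m$. All the degrees occurring in $\Phi$ and in $\sigma_j$ are at least $n$ and congruent to $N$ modulo $n$. Moreover
\[
\sigma_j=\frac1q\sum_a\frac1{p(\hat x(a))}\Big[\sum_kg_{j,k}(a)\|x(a)\|^{kn}\bar\zeta^{N+kn}\Big]_{\hat x(a)},
\]
where $1\le\|x(a)\|^n\le e^\eps$. By \eqref{eq:nodes} and the choice of $\eps$ and $q$, we get $\|\sigma_j\|\le68e^5$. This proves (b).

\emph{Step 5: the relations.} By \eqref{eq:growth}, the function $p\circ x$ is bounded on $|s|<3\rho$ by a uniform constant. The holomorphic functions on that disc which satisfy this bound and have modulus at least $e^{-5}$ on $\mathcal N$ form a compact family.

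For each member $p_0$ of the family choose a contour $\Gamma$ as follows. It consists of a circle of radius in $[\rho,2\rho]$ on which $p_0\ne0$, together with small negatively oriented circles around the zeros of $p_0$ inside it. Since $W$ is continuous off $\mathcal N$, we can arrange that $\int_\Gamma W\,|ds|<\eta_1$ and that $\mathcal N$ is interior to the closed region bounded by $\Gamma$. On that region $|p_0|$ is bounded below, and so are all functions near $p_0$. By compactness, finitely many contours suffice. We use one for which $|p\circ x|$ has a uniform positive lower bound on the region. By \eqref{eq:growth}, the same is true of $|p\circ\hat x|$.

The residue of $r_{l,k}$ at $a$ is $\alpha_{l,k}(a)/q$, so the residue theorem gives
\[
\sum_jc_j^l\sigma_j=\frac1{2\pi\ii}\int_\Gamma\frac1{p(\hat x(s))}\Big[\sum_kr_{l,k}(s)\|x(s)\|^{kn}\bar\zeta^{N+kn}\Big]_{\hat x(s)}ds.
\]
Approximate this integral within $\eta/2$ by a Riemann sum $\sum_x[\theta_{l,x}]_x$, with the same points for all $l$. For large $n$ these points are within $\delta$ of $y$. Put $\lambda_x=\max_l\|\theta_{l,x}\|_\infty$, discarding points with $\lambda_x=0$, and $\omega_x=\sup_\zeta|\Phi(\zeta x)|$. Note that $\omega_{\hat x(s)}\le|p(\hat x(s))|\sup_{|z|\le1}|H(z,s)|$. By \eqref{eq:growth} and the definition of $W$, a fine enough Riemann sum satisfies
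\[
\sum_x\lambda_x\le B',\qquad\sum_x\lambda_x\omega_x\le\eta_1,
\]
with $B'$ uniform.

Fix $K>B'^2/(32\eta_1^2)$ and put
\[
\pi_x=\frac{\lambda_x}{32\eta_1K(\omega_x+\eta_1/B')},\qquad\kappa_{l,x}=\frac{\theta_{l,x}}{\pi_x}.
\]
Then $\sum\pi_x<1$, $\sum\pi_x\omega_x^2\le1/(16K)$ and $\sum\lambda_x^2/\pi_x\le64K\eta_1^2$. We give the remaining mass to the point $y$, with $\kappa_{l,y}=0$. Since $H(z,0)=0$, the polynomial $\Phi$ vanishes on $\T y$. So (c) and (d) hold.
\end{proof}

\subsection{The iteration}

\begin{proposition}\label{prop:round}
If $X$ is round and $\dim X\ge2$, the hypotheses of Lemma \ref{lem:sum} on $F_k$ and $S_k$ can be met with an absolute constant. If the norm is Fr\'echet differentiable on a dense set, so can those on $J_k$.
\end{proposition}

\begin{proof}
Fix $E$, take $\eta$ from Lemma \ref{lem:stage} and $K,B$ from Lemma \ref{lem:local}, and let $C=68e^5$. In our stages $\mu$ will be a convex combination, with weights $\mu_y$, of the Haar measures of finitely many distinct circles $\T y$, $y\in Y\subset S_X$. Each $\tau_{l,y}(\zeta)=\tau_l(\zeta y)$ will be a trigonometric polynomial. We start from a single circle.

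\emph{The inductive step.} Take a stage of order $k<K$, and functionals $\varphi_y\in S_{X^*}$ with $\varphi_y(y)=1$. By \eqref{eq:room} there are trigonometric polynomials $u_y$ with $0\le u_y(\zeta)<1-\|F(\zeta y)\|$ and $\sum_y\mu_y\int u_y\,d\m=1/4$. Choose a finite dimensional subspace $\mathcal L\subset X^*$ containing the $\varphi_y$, such that $F$ is a polynomial in elements of $\mathcal L$ and no two points of $Y$ are proportional on $\mathcal L$.

Apply Lemma \ref{lem:local} at each $y$, with $\Psi$ spanning $\{\psi\in\mathcal L:\psi(y)=0\}$. We obtain $\Phi_y$, $\sigma_{y,j}$ and a family $Y_y$ of new points. Reading $u_y$ as a Laurent polynomial, set
\[
\Theta_y=u_y(\varphi_y)\Phi_y,\qquad F'=F+\sum_y\Theta_y,\qquad s_j'=s_j+\sum_y\mu_y\sigma_{y,j}.
\]
For $x\in Y_y$ put $\mu'_x=\mu_y\pi_x$ and $\tau'_{l,x}=\tau_{l,y}+\kappa_{l,x}$. We now let $\delta\to0$. All the terms $o(1)$ below are uniform on $\overline B_X$.

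By (a), $\Theta_y$ is a finite type polynomial and $\|\Phi_y(x)\|\le B|\varphi_y(x)|^{1/\delta}$. Writing $\varphi_y(x)=\zeta|\varphi_y(x)|$ with $\zeta\in\T$, we get $\Theta_y(x)=u_y(\zeta)\Phi_y(x)+o(1)$. On the set $\Omega_y=\{x\in\overline B_X:\|\Phi_y(x)\|\ge\sqrt\delta\}$ we have $|\varphi_y(x)|=1-o(1)$ and $|\psi(x)|\le\sqrt\delta$ for $\psi\in\Psi$. Therefore
\begin{equation}\label{eq:local}
(x-\zeta y)|_{\mathcal L}=o(1)\qquad(x\in\Omega_y).
\end{equation}
Thus the sets $\Omega_y$ are disjoint for small $\delta$. On $\Omega_y$ we have $\|F'(x)\|\le\|F(\zeta y)\|+u_y(\zeta)+o(1)$, and off their union $F'=F+o(1)$. So $\|F'\|<1$.

The functionals $s_j$ involve finitely many Taylor terms, so they annihilate the $\Theta_y$ for small $\delta$. By (b),
\[
T_{F'}s_j'=T_Fs_j+\sum_y\mu_y\Big(\int u_y\,d\m\Big)T_{\Phi_y}\sigma_{y,j},
\]
and \eqref{eq:st1} follows for $k+1$. Condition \eqref{eq:st2} follows from (c), because $[\tau_{l,y}]_x=[\tau_{l,y}]_y+o(1)$ for $x\in Y_y$. For such $x$,
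\begin{equation}\label{eq:newpoints}
F'(\zeta x)=F(\zeta y)+u_y(\zeta)\Phi_y(\zeta x)+o(1).
\end{equation}
The first two terms on the right have disjoint spectra in $\zeta$, and so do $\tau_{l,y}$ and $\kappa_{l,x}$. Hence (d) gives \eqref{eq:st3}. The inequalities \eqref{eq:st2} and \eqref{eq:st3} are strict. So, after fixing $\delta$, we can move the new points slightly to make their circles distinct. This is a stage of order $k+1$.

\emph{The Lipschitz estimate.} Suppose that the norm is Fr\'echet differentiable on a dense set. We then choose the initial point, and move all the new points, within that set. Let $J=\sum_{n\ge1}P^nF/n$, so that $RJ=F$. We claim that at order $k$ we can maintain
\begin{equation}\label{eq:lip}
\|dJ\|\le1+\frac kK,\qquad\|dJ(\zeta y)-\bar\zeta F(\zeta y)\otimes\varphi_y\|\le\frac kK\quad(y\in Y,\ \zeta\in\T).
\end{equation}

By (a), $\Theta_y$ is a sum of terms $\Pi v$ with $\sum\|v\|$ bounded independently of $\delta$. Here $\Pi$ is a product of functionals $\phi\in\overline B_{X^*}$ with $|\phi(y)-1|\le\delta$, at least $1/\delta-\deg u_y$ of which equal $\varphi_y$. By \v Smulian's lemma \cite{DGZ}, all these factors satisfy $\|\phi-\varphi_y\|=o(1)$. With $\varphi_y(x)=\zeta|\varphi_y(x)|$, this gives
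\[
\|\phi-\bar\zeta\phi(x)\varphi_y\|\le1-|\varphi_y(x)|+o(1).
\]
Also $|(\Pi/\phi)(x)|\le|\varphi_y(x)|^{1/\delta-\deg u_y-1}$. Now $d\Pi(x)/\deg\Pi$ is the average of $(\Pi/\phi)(x)\,\phi$ over the factors $\phi$, so it equals $\bar\zeta\Pi(x)\varphi_y+o(1)$. Hence $\Theta_y$ contributes $\bar\zeta\Theta_y(x)\otimes\varphi_y+o(1)$ to $dJ'(x)$.

Off the sets $\Omega_y$ we get $dJ'=dJ+o(1)$. On $\Omega_y$, by \eqref{eq:local} and \eqref{eq:lip},
\[
\|dJ'(x)\|\le\|F(\zeta y)\|+\frac kK+u_y(\zeta)+o(1)\le1+\frac kK+o(1).
\]
For $x\in Y_y$, \eqref{eq:newpoints} gives $\|dJ'(\zeta x)-\bar\zeta F'(\zeta x)\otimes\varphi_y\|\le k/K+o(1)$. By \v Smulian's lemma again, the norming functionals of all points within $\delta$ of $y$ equal $\varphi_y+o(1)$. So \eqref{eq:lip} holds for $k+1$, also after the new points are moved.

\emph{Conclusion.} At order $K$, Lemma \ref{lem:stage} gives $S$ with $T_FS=I$ and $\|S\|\le16C+2$. In the smooth case also $\|dJ\|\le2$.

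Take linearly independent $\psi_1,\psi_2\in X^*$ and consider the disjoint non-empty open cones $U_k=\{x:|\psi_2(x)-k\psi_1(x)|<|\psi_1(x)|/2\}$. We run the construction successively for $E=E_k$, starting at a point of $U_k$ and always including $\psi_1,\psi_2$ in $\mathcal L$. If $\delta$ is small at each step, then all the new points and all the sets $\Omega_y$ lie in $U_k$. So we can make $F_k$, and in the smooth case $dJ_k$, smaller than $2^{-k}$ off $U_k$. We can also make all the degrees involved in $F_k$ and $S_k$ larger than those used for $E_1,\dots,E_{k-1}$. Then $T_{F_k}S_l=\delta_{kl}I$, and the sums in Lemma \ref{lem:sum} are at most $3$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Part (a) follows from Lemma \ref{lem:sum} and Propositions \ref{prop:flat} and \ref{prop:round}. The same results give (b) for the subspace $Y\subset X$ provided by (S). Finally, $\Go(B_Y)$ is $1$-complemented in $\Go(B_X)$ by \cite[Prop.~4.1]{ADGM}.
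\end{proof}

Condition (S) was used only to obtain \eqref{eq:lip}, so it is not needed when $X$ is not round. We have not been able to remove it in general.

\begin{question}
Does $\Go(B_X)$ contain a complemented copy of $C_1$ for every $X$ with $\dim X\ge2$?
\end{question}

\section{Complementation in the bidual and Schauder bases}\label{sec:appl}

Cabello S\'anchez and Garc\'ia \cite{CG} asked whether $\Hinf(B_{X^{**}})$ is isomorphic to a complemented subspace of $\Hinf(B_X)^{**}$ if $X^{**}$ has the bounded approximation property. This was confirmed in \cite[Section 5]{ADGM} when $X^{**}$ has the MAP, and the Lipschitz version was proved there assuming also symmetric regularity. For separable spaces no approximation property is needed. Unlike the embedding in \cite{ADGM}, ours is not canonical.

\begin{corollary}
Let $X$ be separable or, more generally, let $X^{**}$ have density character at most $2^{\mathfrak c}$. Then $\Hinf(B_{X^{**}})$ is isomorphic to a complemented subspace of $\Hinf(B_X)^{**}$. If $X$ satisfies {\rm(S)}, the same holds with $\HL$ in place of $\Hinf$.
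\end{corollary}

\begin{proof}
The case $\dim X\le1$ is trivial. Otherwise, by Theorem \ref{th:main}, the bidual in question contains a complemented copy of $C_\infty^{**}$. We can write $C_\infty\equiv(\sum_kC(\beta\N,E_k^*))_{\ell_\infty}$. So $C_\infty^*$ contains, complemented, the $\ell_1$-sum of the spaces of $E_k$-valued measures on $\beta\N$, and hence its atomic part $\ell_1(2^{\mathfrak c},C_1)$. Therefore $\ell_\infty(2^{\mathfrak c},C_\infty)$ is complemented in $C_\infty^{**}$. The spaces $\G(B_{X^{**}})$ and $\Go(B_{X^{**}})$ have density character at most $2^{\mathfrak c}$, so Lemma \ref{lem:johnson} applies.
\end{proof}

Our last result upgrades the transfer of the MAP proved in \cite{Mu,ADGM}. It applies even to reflexive spaces with the MAP and no basis, which exist by \cite{Sz}.

\begin{corollary}
Let $X$ be separable with the MAP and $\dim X\ge2$. Then $\G(B_X)$ has a Schauder basis. If $X$ satisfies {\rm(S)}, so does $\Go(B_X)$.
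\end{corollary}

\begin{proof}
Let $Z$ be either predual. It is separable and has the MAP, so it has the commuting MAP \cite{CK}. By Theorem \ref{th:main}, $Z\simeq Z\oplus C_1$.

Given a finite dimensional $Z_0\subset Z$, take a finite rank operator $T$ with $\|T\|\le2$ which is the identity on $Z_0$. The map $(z,v)\mapsto(Tz+v,(I-T)(Tz+v))$ is a finite rank projection on $Z\oplus_1T(Z)$, of norm at most $8$, which fixes $Z_0$. Identifying $T(Z)$ with a distant summand of $C_1$, we see that the identity of $Z\oplus C_1$ is a pointwise limit of uniformly bounded finite rank projections. A separable space with this property and the commuting bounded approximation property has a finite dimensional decomposition \cite[Section 6]{Ca}. Let $(Z_n)$ be such a decomposition of $Z$.

By \cite{Pe} there are finite dimensional spaces $Z_n'$ such that the $Z_n\oplus_1Z_n'$ have bases with uniformly bounded constants. Then $Z\oplus(\sum Z_n')_{\ell_1}$ has a basis. This space is isomorphic to $Z$, because $C_1\oplus(\sum Z_n')_{\ell_1}\simeq C_1$.
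\end{proof}

\end{document}
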